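\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{stmaryrd}
\usepackage{float,tabularx,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\fm}{\mathfrak m}
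\newcommand{\so}{\mathfrak{so}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\bM}{\mathbf M}

\title{\textbf{Pontryagin Cycles and Unit Vector Fields on Spheres:\\ Area Minimization and Uniqueness}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the infimum of the volumes of unit vector fields on the round five-sphere is $128\pi^3/35$, and that it is not attained. More generally, for every $m\ge5$, the Pontryagin cycles are the only mass minimizers in the nonzero $m$-dimensional mod $2$ homology class of the unit tangent bundle of $\Sp^m$. This proves Pedersen's conjecture \cite{Ped93} in every dimension in which it was posed, and completes the solution of the problem of Gluck and Ziller \cite{GZ86}. The proof combines a Crofton formula for reflections with a sharp inequality for planes of skew-symmetric matrices.
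\end{abstract}

\noindent\textbf{Keywords.} Area-minimizing; unit vector fields; Pontryagin cycles; determinantal varieties; integral geometry.

\noindent\textbf{2020 Mathematics Subject Classification.} 49Q05, 49Q15, 53C65, 53C38.

\tableofcontents

\section{Introduction}

Proving that a given cycle has least area in its homology class is a basic problem of geometric measure theory. For cones, the available methods include calibrations, Lawlor's curvature criterion, and the projection arguments of Morgan and Liu \cite{HL82,Law91,Mor89,Liu26}. Using Liu's moderation criterion, Cui, Jiao and Zhu \cite{CJZ26} recently finished the classification of area-minimizing real determinantal cones begun in \cite{Ped93,KL99}. The rank-one cones entered this story as the singularities of certain compact cycles, which Pedersen proposed as the answer to a variational problem for vector fields. This paper is about those cycles.

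\begin{definition}[Volume of a unit vector field]
Identify the unit tangent bundle of the unit sphere $\Sp^m$ with the Stiefel manifold
\[
M=\{X=(p,v)\in M_{(m+1)\times2}(\R):X^TX=I\},
\]
and give it the Sasaki metric $|dp|^2+|dv|^2-(p\cdot dv)^2$. The \emph{volume} of a unit vector field $v$ is the $m$-dimensional area of its graph in $M$:
\[
\vol(v)=\int_{\Sp^m}\sqrt{\det\bigl(I+(\nabla v)^T\nabla v\bigr)}.
\]
\end{definition}

\begin{definition}[Pontryagin cycles and fields]
For $E=(e_1,e_2)\in M$, the \emph{Pontryagin cycle} with vertex $E$ is the determinantal variety
\[
P(E):=\{X\in M:\rank(X-E)\le1\}.
\]
It is the closure of the graph of the \emph{Pontryagin field}
\[
v_E(p)=e_2+\frac{p\cdot e_2}{1-p\cdot e_1}\,(e_1-p),\qquad p\in\Sp^m\setminus\{e_1\}.
\]
Its volume is $\beta_{m-1}\vol(\Sp^m)$, where $\beta_j:=4^j\big/\binom{2j}{j}$; see Lemma~\ref{lem:geometry}.
\end{definition}

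Gluck and Ziller \cite{GZ86} asked which unit vector fields on an odd-dimensional sphere have least volume. They showed by a calibration that on $\Sp^3$ the answer is the Hopf fields. Johnson \cite{Joh88} found that the Hopf fields are unstable in higher dimensions. Pedersen \cite{Ped93} then introduced the singular fields $v_E$, whose volume is smaller than that of the Hopf fields for $m\ge5$. She conjectured that both of the following questions have a positive answer for odd $m\ge5$; see also \cite{DGS13} and the monograph \cite{GM23}.

\begin{question}\label{q:inf}
Is $\vol(v_E)$ the infimum of the volumes of smooth unit vector fields on $\Sp^m$?
\end{question}

\begin{question}\label{q:cycle}
Does $P(E)$ minimize mass in its homology class, and is the least volume achieved only by the singular fields $v_E$?
\end{question}

The tangent cone of $P(E)$ at $E$ is the cone $C(2,m-1,1)$ of $2\times(m-1)$ matrices of rank at most one. It is area-minimizing (modulo $2$ when $m$ is even) for $m\ge5$ by \cite{Ped93}, and for $m=4$ by \cite{CJZ26}. On the global problem, Brito, Chac\'on and Naveira \cite{BCN04} proved that $\vol(v)\ge\beta_{(m-1)/2}\vol(\Sp^m)$ for odd $m$. The right side is the volume of the radial field, which is singular at two antipodal points. Matuzas \cite{Mat26} recently showed that for $m\ge5$ the infimum lies strictly above this bound. Table~\ref{tab:status} compares these results with ours.

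\begin{table}[H]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabularx}{\textwidth}{>{\raggedright\arraybackslash}p{0.14\textwidth}>{\raggedright\arraybackslash}p{0.41\textwidth}>{\raggedright\arraybackslash}X}
\toprule
Dimension & Earlier results & This paper\\
\midrule
$m=2$ & Pontryagin fields minimize \cite{BGM10} & --\\
$m=3$ & Hopf fields minimize \cite{GZ86} & --\\
$m=4$ & Tangent cone minimizes mod $2$ \cite{CJZ26} & Not decided\\
$m=5$ & $\frac83\pi^3<\inf\vol\le\frac{128}{35}\pi^3$ \cite{BCN04,Mat26,Ped93} & $\inf\vol=\frac{128}{35}\pi^3$, not attained\\
$m\ge7$ odd & $\beta_{(m-1)/2}<\inf\vol/\vol(\Sp^m)\le\beta_{m-1}$ \cite{BCN04,Mat26,Ped93} & $\inf\vol=\beta_{m-1}\vol(\Sp^m)$, not attained\\
$m\ge6$ even & Tangent cone minimizes mod $2$ \cite{Ped93} & The $P(E)$ are the only minimizers mod $2$\\
\bottomrule
\end{tabularx}
\caption{The least volume problem in the unit tangent bundle of $\Sp^m$.}
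\label{tab:status}
\end{table}

\paragraph{Main results.}
Our first result (Theorems~\ref{thm:min} and~\ref{thm:unique}) holds for every $m\ge5$, odd or even. Each mod $2$ cycle $T$ in the nonzero class of $H_m(M;\Z_2)$ satisfies
\[
\bM(T)\ \ge\ \frac{4^{m-1}}{\binom{2m-2}{m-1}}\,\vol(\Sp^m),
\]
and equality holds only for the Pontryagin cycles.

Our second result (Theorem~\ref{thm:fields}) answers Questions~\ref{q:inf} and~\ref{q:cycle} affirmatively for all odd $m\ge5$. It also shows that every minimizing sequence of vector fields subconverges to a Pontryagin field. The first case, $\Sp^5$, is the delicate one, and it dictates the form of our estimates. There the Hopf fields exceed the infimum only by the factor $35/32$, and the last step of the proof is the inequality $9\sqrt2\,\pi<40$.

No calibration can give these results. For odd $m$, the graphs of the radial field and of its negative join to form an integral cycle homologous to $2P(E)$, and its mass $2\beta_{(m-1)/2}\vol(\Sp^m)$ is less than $2\bM(P(E))$. We instead count intersections modulo $2$ with a family of cycles generated by reflections. Averaging such counts is an established method \cite{Mor89,Le93,How93}. As with a moderation \cite{Liu26,CJZ26}, it reduces the problem to showing that the tangent planes of the candidate maximize a function on a Grassmannian. Our main contributions are the choice of the family and the proof of the resulting inequality, Proposition~\ref{prop:key}.

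\paragraph{Organization.}
Section~\ref{sec:criterion} proves the reflection criterion. Section~\ref{sec:min} establishes the sharp inequality and deduces that $P(E)$ is minimizing. Section~\ref{sec:unique} classifies the minimizers, and Section~\ref{sec:fields} treats vector fields.

\section{A reflection criterion}\label{sec:criterion}

Throughout, $k=m-1$ and $n=m+1$, so $\dim M=2k+1$. We use the standard theory of mod $2$ currents, including the area formula and the constancy theorem \cite{Fed69,MS18}. Since $w_m(\Sp^m)=0$, the Gysin sequence of $M\to\Sp^m$ shows that $H_m(M;\Z_2)\cong H_m(\Sp^m;\Z_2)=\Z_2$, and that a fiber is nonzero in $H_{m-1}(M;\Z_2)$. We call a finite-mass mod $2$ $m$-cycle \emph{essential} if its class is nonzero.

Give $\so(n)$ the inner product $\langle A,B\rangle=\frac12\tr A^TB$, and write $e\wedge e'=e{e'}^T-e'e^T$. Then $\langle A,e\wedge e'\rangle=e\cdot Ae'$. For $X\in M$ let $\fm_X$ be the span of all $e\wedge e'$ with $e\in\im X$. The map $A\mapsto AX$ restricts to an isometry $\fm_X\to T_XM$ and vanishes on $\fm_X^\perp$. We use it to regard tangent and normal planes of an $m$-cycle as subspaces of $\fm_X$. The normal planes $N_XT$ have dimension $k$.

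For unit vectors $u,p\in\R^n$ and $a\in\R^2$, put
\[
r_u=I-2uu^T,\qquad F(a,p)=\{X\in M:Xa=p\}.
\]
Each $F(a,p)$ is a $k$-sphere. If $Xa=Ea$ and $X\ne E$, then the reflection exchanging $Xa'$ and $Ea'$, for a unit vector $a'\perp a$, carries $E$ to $X$. Hence
\begin{equation}\label{eq:descriptions}
P(E)=\bigcup_{a\in\Sp^1}F(a,Ea)=\{r_uE:[u]\in\RP^m\}.
\end{equation}
The map $[u]\mapsto r_uE$ embeds the connected open set $\{E^Tu\neq0\}$ onto $P(E)\setminus\{E\}$. Thus $P(E)$ carries a mod $2$ cycle, the push-forward of $\RP^m$, which is an integral cycle when $m$ is odd. It is essential, because $[u]\mapsto r_ue_1$ is a bijection from $\{u\cdot e_1\ne0\}$ to $\Sp^m\setminus\{e_1\}$.

\begin{definition}
For a $k$-plane $Z\subset\so(n)$ with orthonormal basis $A_1,\dots,A_k$, let $D(u)$ be the $k$-dimensional volume of the parallelepiped spanned by $A_1u,\dots,A_ku$, and set
\[
\Phi(Z):=\int_{\Sp^m}D(u)\,du.
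\]
For a mod $2$ $m$-cycle $T$, identified with a rectifiable set carrying it, and $(E',\nu)\in M\times\Sp^m$, set
\[
N_T(E',\nu):=\#\{[u]\in\RP^m:\ u\perp\nu,\ r_uE'\in T\}.
\]
\end{definition}

The function $\Phi$ is invariant under conjugation by $O(n)$. Changing the carrier of $T$ by an $\cH^m$-null set changes $N_T$ only on a null set. The parity statement below is a form of the classical description of the homology of Stiefel manifolds by products of reflections \cite[\S3.D]{Hat02}.

\begin{theorem}[Reflection criterion]\label{thm:criterion}
Every essential cycle $T$ satisfies
\begin{equation}\label{eq:criterion}
\int\Phi(N_XT)\,d\|T\|(X)\ \ge\ \int_{P(E)}\Phi(N_XP(E))\,d\cH^m(X).
\end{equation}
Equality holds if and only if $N_T=1$ almost everywhere.
\end{theorem}

\begin{proof}
Fix $\nu$, let $\RP_\nu\cong\RP^k$ be the space of lines in $\nu^\perp$, and define
\[
\Psi_\nu:M\times\RP_\nu\to M,\qquad \Psi_\nu(X,[u])=r_uX.
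\]
The push-forward of $T\times\RP_\nu$ is a top-dimensional mod $2$ cycle in $M$. It is therefore $0$ or $\llbracket M\rrbracket_2$, and it depends only on the homology class of $T$. Its multiplicity at almost every $E'$ is $N_T(E',\nu)$ modulo $2$.

We compute the count for $P(E)$. For almost every $E'$, the matrix $\Delta=E'-E$ has rank two and $\Delta^T\nu\ne0$. Now $r_uE'\in P(E)$ means that $r_uE'a=Ea$ for some unit vector $a$, that is, $[u]=[\Delta a]$. The condition $u\perp\nu$ determines $a$ up to sign. So $N_{P(E)}=1$ almost everywhere. Consequently $N_T$ is odd, and hence at least $1$, almost everywhere.

The differential of $\Psi_\nu$ at $(X,[u])$, followed by the isometry $r_u$, is
\[
(Y,\zeta)\longmapsto Y+2(u\wedge\zeta)X,\qquad Y\in T_XM,\quad\zeta\in\{u,\nu\}^\perp.
\]
Take orthonormal bases $A_i$ of $N_XT$ and $\zeta_j$ of $\{u,\nu\}^\perp$. The Jacobian of $\Psi_\nu$ on $T\times\RP_\nu$ is then $2^k|\det(\zeta_j\cdot A_iu)|$. The vectors $A_iu$ lie in the $(k+1)$-dimensional space $u^\perp$, so the mean of this Jacobian over unit vectors $\nu\perp u$ is a fixed positive multiple of $D(u)$. The area formula and Fubini's theorem give
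\[
\int_{\Sp^m}\int_MN_T(E',\nu)\,dE'\,d\nu=c_m\int\Phi(N_XT)\,d\|T\|(X)
\]
with $c_m>0$ depending only on $m$. Comparing $T$ with $P(E)$ proves both assertions.
\end{proof}

\section{The Pontryagin cycle \texorpdfstring{$P(E)$}{P(E)}}\label{sec:min}

In this section $k\ge4$. We show that the normal planes of $P(E)$ maximize $\Phi$ among all $k$-planes in $\fm_X$.

\subsection{The normal planes}

Call a $k$-plane $Z\subset\fm_X$ \emph{special} if $Z\subset p\wedge\R^n$ for some unit vector $p=Xa$. The space $p\wedge\R^n$ is the normal space of $F(a,p)$ at $X$. So $Z$ is special exactly when its orthogonal complement contains the tangent space of one of these spheres. A special plane has the form $p\wedge K$ with $K\subset p^\perp$ and $\dim K=k$. Any two are conjugate under $O(n)$, so $\Phi$ takes the same value $\Phi_0>0$ on all of them.

\begin{lemma}\label{lem:geometry}
The normal planes of $P(E)\setminus\{E\}$ are special, and $\bM(P(E))=\beta_k\vol(\Sp^m)$.
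\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:descriptions}. For the second, the differential of $u\mapsto r_uE$, followed by $r_u$, is $\zeta\mapsto2(u\wedge\zeta)E$. Write $u=\kappa e+\sqrt{1-\kappa^2}\,w$ with unit vectors $e\in\im E$ and $w\perp\im E$. If $\zeta\perp u$ lies in $\im E+\R w$, then $u\wedge\zeta\in\fm_E$. For the remaining $k-1$ directions, $u\wedge\zeta$ projects to $\kappa\,e\wedge\zeta$. The Jacobian is therefore $2^m\kappa^{k-1}$. Under normalized measure on $\Sp^m$, the variable $\kappa^2$ has the beta distribution with parameters $(1,k/2)$. Thus, by the duplication formula,
\[
\frac{\bM(P(E))}{\vol(\Sp^m)}=2^k\cdot\frac k2\,\mathrm B\Bigl(\frac{k+1}2,\frac k2\Bigr)=\beta_k.\qedhere
\]
\end{proof}

By homogeneity we may assume that $\im X$ is the first factor of $\R^n=\R^2\oplus\R^k$, and we write $\fm=\fm_X$. Let $J$ be the rotation of $\R^2$ by $\pi/2$. An orthonormal basis of a $k$-plane $Z\subset\fm$ acts on $u=(x,y)$ by
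\[
A_iu=(t_iJx-Y_i^Ty,\ Y_ix),\qquad t_i\in\R,\quad Y_i\in M_{k\times2}(\R).
\]
Let $t=(t_1,\dots,t_k)^T$, and let $L(x)$ be the $k\times k$ matrix with rows $(Y_ix)^T$. Orthonormality says that
\begin{equation}\label{eq:orthonormal}
L(a)L(a)^T+L(Ja)L(Ja)^T=I-tt^T\qquad(|a|=1).
\end{equation}
Define
\begin{equation}\label{eq:rho}
\mu=1+\frac{|t|^2}{k-1},\qquad\Omega=\mu I-\frac{tt^T}{k-1},\qquad\rho(x)=\frac1k\tr\bigl(L(x)^T\Omega L(x)\bigr).
\end{equation}
The matrix $\Omega$ fixes $t$ and equals $\mu I$ on $t^\perp$. By \eqref{eq:orthonormal}, $\rho$ is a nonnegative quadratic form on $\R^2$ of trace $1$. Let $\delta=\delta(Z)\in[0,\frac14]$ be its determinant, which does not depend on the basis. Then $\delta=0$ if and only if $L(a)=0$ for some $a\ne0$, that is, if and only if $Z$ is special.

\begin{proposition}\label{prop:key}
For each $k\ge4$ there is $\varepsilon_k>0$ such that every $k$-plane $Z\subset\fm$ satisfies
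\[
\Phi(Z)\le\bigl(1-\varepsilon_k\,\delta(Z)\bigr)\,\Phi_0 .
\]
\end{proposition}

The proof occupies the next two subsections. Both sides are continuous in $Z$, so we assume from now on that the polynomial
\[
f(x):=\det L(x)
\]
is not identically zero. Matrix norms below are Frobenius norms, and $\adj$ denotes the adjugate.

\subsection{Reduction to an integral over a circle}

We first attach a vector field to $Z$. Put
\[
\xi(x)=\frac1kJ\nabla f(x),\qquad g(x)=-\adj L(x)\,t,\qquad h(x)=\text{trace-free part of }\frac{\adj L(x)\,L(Jx)}{|x|^2},
\]
and
\[
V(u)=\bigl(\xi(x),\ g(x)+h(x)y\bigr).
\]
The matrix $h$ is homogeneous of degree $k-2\ge2$, so it is $C^1$ on $\R^2$. The field $V$ is homogeneous of degree $k-1$, and $\dv V=\dv\xi+\tr h=0$. A dot will denote differentiation along $V$.

\begin{lemma}\label{lem:V}
On the set $\{f\neq0\}$ we have $D^2=|u|^2|V|^2-(u\cdot V)^2$ and
\[
\dot V=-Hu,\qquad\dot h=-h^2-HI,\qquad\text{where }H=-\tfrac1k\tr(h^2).
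\]
\end{lemma}

\begin{proof}
We have $\xi\cdot Jx=f$ and $\xi\cdot x=-\frac1k\nabla f\cdot Jx$. Also $\tr(\adj L(x)L(Jx))=\nabla f\cdot Jx$. Expanding $\xi$ in the basis $x,Jx$ gives $L(x)h=L(\xi)$. Hence
\begin{equation}\label{eq:perp}
(V\cdot A_iu)_{i=1}^k=ft-L(\xi)y+L(x)(g+hy)=0.
\end{equation}
In the exterior algebra of $\R^n$, the component of $A_1u\wedge\dots\wedge A_ku$ along $\Lambda^k\R^k$ is $f$. The component of $u\wedge V$ along $\Lambda^2\R^2$ is $\xi\cdot Jx=f$ as well. By \eqref{eq:perp} and skew-symmetry, the two multivectors represent orthogonal complements. They are therefore Hodge dual up to sign, which gives the formula for $D$.

The $2\times2$ matrix $d\xi$ is trace-free and $d\xi(x)=(k-1)\xi$. By Cayley--Hamilton, $\dot\xi=-Hx$ with $H=\det(d\xi)/(k-1)$, a function of $x$. Differentiating \eqref{eq:perp} along $V$ gives $\dot V\cdot A_iu=0$, so $\dot V$ lies in the span of $u$ and $V$. Since $x$ and $\xi$ are independent, $\dot V=-Hu$. The part of this identity that is linear in $y$ reads $\dot h+h^2=-HI$. Taking the trace identifies $H$.
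\end{proof}

We will integrate by parts along $V$ using the following test function. For $|\alpha|<\pi/2$ set
\[
b=\frac{\int_0^{\pi/2}\cos^{2k}\theta\,d\theta}{\int_0^{\pi/2}\cos^{2k-1}\theta\,d\theta},\qquad
\Gamma(\alpha)=\frac1{\cos^{2k}\alpha}\int_0^\alpha(\cos\theta-b)\cos^{2k-1}\theta\,d\theta .
\]
The last integral vanishes at $\alpha=\pm\pi/2$ by the choice of $b$, and so it vanishes there to order $2k$. Thus $\Gamma$ is odd and smooth on the closed interval. With $s=\sin\alpha$ and $c=\cos\alpha$, it satisfies
\begin{equation}\label{eq:ode}
c\,\Gamma'-2ks\,\Gamma=c-b.
\end{equation}

\begin{lemma}\label{lem:Gamma}
On $[-\pi/2,\pi/2]$ we have $0<\Gamma'\le\dfrac1{2k(1+c)}$.
\end{lemma}

\begin{proof}
Write $b=b_k$. By Wallis' formulas, $b_k=\pi k\beta_k^{-2}<1$ and $b_k\to1$. The ratio of consecutive terms of the sequence $4kb_k/(4k-1)$ is $1-(16k^3+12k^2)^{-1}$. So this sequence decreases to $1$, and $1-b<1/(4k)$.

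Let $G=\Gamma'$, an even function. Differentiating \eqref{eq:ode} and eliminating $\Gamma$ gives
\begin{equation}\label{eq:G}
sc\,G'=(1+2ks^2)G-(1-bc).
\end{equation}
At a minimum point of $G$ on $[0,\pi/2]$ the left side vanishes, even if the point is an endpoint. Hence $G>0$.

Likewise, at a maximum point of $(1+c)G$ we have $sc\,((1+c)G)'=0$, that is, $sc\,G'=c(1-c)G$. At this point \eqref{eq:G} yields
\[
G=\frac{1-bc}{1-c+c^2+2k(1-c^2)}.
\]
The inequality $2k(1+c)G\le1$ is then equivalent to $2k(1-b)\,c(1+c)\le1-c+c^2$. This holds because $2k(1-b)<\frac12$ and $1-c+c^2-\frac12c(1+c)=\frac12(1-c)(2-c)\ge0$.
\end{proof}

\begin{proposition}\label{prop:circle}
For $a\in\Sp^1$ define
\[
\cE(a)=|\xi(a)|^2+|g(a)|^2+\frac{k+1}{k(k-1)}\,|h(a)|^2 .
\]
Then
\[
\frac{\Phi(Z)}{\Phi_0}\le\frac{\int_{\Sp^1}\sqrt{\cE(a)}\,da}{\int_{\Sp^1}|a_1|^{k-1}\,da}.
\]
\end{proposition}

\begin{proof}
Put
\[
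\lambda=\frac1{k(2k-1)},\qquad\eta=|h|^2,\qquad R=\sqrt{|V|^2+\lambda\eta|u|^2},\qquad\sin\alpha=\frac{u\cdot V}{|u|R},
\]
with $|\alpha|\le\pi/2$. Consider the vector field $\cX=|u|^{-2k}\Gamma(\alpha)V$, extended by zero where $R=0$. The angle $\pi/2-\alpha$ is the angle between $(u,0)$ and the vector $(V,\sqrt\lambda\,|u|h)$ of length $R$. So $|\nabla\alpha|\le C/R$ locally, and $\cX$ is locally Lipschitz on $\R^n\setminus\{0\}$. It is homogeneous of degree $1-n$, so its flux through a sphere centered at $0$ does not depend on the radius. Therefore
\begin{equation}\label{eq:flux}
\int_{\Sp^m}\dv\cX=0.
\end{equation}

\medskip\noindent\textbf{Step 1. The divergence.}
Work at a point with $|u|=1$ and $f\ne0$. There $u\cdot V=Rs$, and Lemma~\ref{lem:V} gives
\begin{equation}\label{eq:D}
0<D^2=R^2c^2-\lambda\eta .
\end{equation}
The same lemma shows that the derivative of $u\cdot V$ along $V$ is $|V|^2-H$, and that
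\[
R\dot R=(\lambda\eta-H)Rs+\tfrac12\lambda\dot\eta .
\]
The derivative of $|u|$ is $Rs$. Differentiating the definition of $\alpha$, we find
\[
Rc\,\dot\alpha=R^2c^2-B,\qquad B:=\lambda\eta(1+s^2)+Hc^2+\frac{\lambda s\dot\eta}{2R}.
\]
Since $\dv V=0$, equation \eqref{eq:ode} gives
\[
\dv\cX=\Gamma'\dot\alpha-2kRs\,\Gamma=R(c-b)-\frac{\Gamma'B}{Rc}.
\]
By \eqref{eq:D}, $D\le Rc-\lambda\eta/(2Rc)$. Hence
\begin{equation}\label{eq:pointwise}
D-\dv\cX\le bR+\frac{\Gamma'B-\lambda\eta/2}{Rc}.
\end{equation}

\medskip\noindent\textbf{Step 2. The error term is nonpositive.}
Let $S$ be the symmetric part of $h$. By Lemma~\ref{lem:V} and $\tr h=0$,
\[
kH=\eta-2|S|^2,\qquad|\dot\eta|=2|\tr(h^Th^2)|=2|\tr(Shh^T)|\le2|S|\,\eta .
\]
From \eqref{eq:D} we have $\sqrt{\lambda\eta}\le Rc$, and so
\[
\Bigl|\frac{\lambda s\dot\eta}{2R}\Bigr|\le c\,|S|\cdot|s|\sqrt{\lambda\eta}\le\frac{2c^2|S|^2}k+\frac{ks^2\lambda\eta}8 .
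\]
The terms containing $|S|^2$ cancel in $B$. Using $\eta/k=(2k-1)\lambda\eta$, we obtain
\[
B\le\lambda\eta\Bigl[1+\Bigl(1+\frac k8\Bigr)(1-c^2)+(2k-1)c^2\Bigr]\le k(1+c)\,\lambda\eta .
\]
For the last inequality, note that the bracket is convex in $c$, is at most $k$ at $c=0$, and equals $2k$ at $c=1$. Lemma~\ref{lem:Gamma} now gives $\Gamma'B\le\lambda\eta/2$. By \eqref{eq:flux} and \eqref{eq:pointwise},
\begin{equation}\label{eq:PhiR}
\Phi(Z)\le b\int_{\Sp^m}R .
\end{equation}

\medskip\noindent\textbf{Step 3. Integration in $y$.}
As $R$ is homogeneous of degree $k-1$, radial projection to the cylinder $\Sp^1\times\R^k$ gives
\[
\int_{\Sp^m}R=\int_{\Sp^1}\int_{\R^k}R(a,y)\,(1+|y|^2)^{-(2k+1)/2}\,dy\,da .
\]
The probability measure on $\R^k$ proportional to this weight has mean $0$ and covariance $I/(k-1)$. So the mean of $R(a,\cdot)^2$ is
\[
|\xi|^2+|g|^2+\frac\eta{k-1}+\lambda\eta\,\frac{2k-1}{k-1}=\cE(a).
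\]
By the Cauchy--Schwarz inequality, $\Phi(Z)\le C_k\int_{\Sp^1}\sqrt{\cE}$, where $C_k$ is $b$ times the total mass of the weight.

Finally, take the special plane with $t=0$ and $L(x)=x_1I$. For it, $h=0$, $B=0$ and $R=|x_1|^{k-1}$, so every inequality above is an equality. Thus $\Phi_0=C_k\int_{\Sp^1}|a_1|^{k-1}$, and the proposition follows.
\end{proof}

\subsection{Verification of the inequality}

We next bound $\cE$ in terms of the quadratic form $\rho$ of \eqref{eq:rho}. Put $q=(k-1)/2$.

\begin{lemma}\label{lem:E}
If $|a|=1$ and $f(a)\ne0$, then, with $\rho=\rho(a)$,
\[
\sqrt{\cE(a)}\le\rho^{\,q}+\frac{\delta\,\rho^{\,q-1}}{k-2+\rho}.
\]
\end{lemma}

\begin{proof}
Write $L=L(a)$, $L'=L(Ja)$, $f'=\nabla f(a)\cdot Ja$ and $\cA=\adj(LL^T)=(\adj L)^T\adj L$. Then
\[
|\xi|^2=f^2+\frac{f'^2}{k^2},\qquad(\adj L)L'=h+\frac{f'}kI,\qquad|g|^2=t^T\cA t .
\]
Multiplying \eqref{eq:orthonormal} by $\cA$ and taking the trace gives
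\[
\tr\bigl(\cA(I-tt^T)\bigr)=kf^2+\frac{f'^2}k+|h|^2=k|\xi|^2+|h|^2 .
\]
It follows that
\[
k\cE=\tr\bigl(\cA(I+(k-1)tt^T)\bigr)+\frac2{k-1}|h|^2 .
\]
Choose $\sigma\in\R$ to minimize $\rho(Ja-\sigma a)$. The minimum is $\delta/\rho$, so $L_\sigma=L'-\sigma L$ satisfies $\tr(L_\sigma^T\Omega L_\sigma)=k\delta/\rho$. Since $h$ is the trace-free part of $(\adj L)L_\sigma$, we have $|h|^2\le\tr(\cA L_\sigma L_\sigma^T)$. Hence
\[
k\cE\le\tr(\cA\Pi),\qquad\Pi=I+(k-1)tt^T+\frac2{k-1}L_\sigma L_\sigma^T .
\]

Let $Q=\Omega^{1/2}LL^T\Omega^{1/2}$. Then $\tr Q=k\rho$ and $\adj Q=\mu^{k-1}\Omega^{-1/2}\cA\,\Omega^{-1/2}$. As $\Omega t=t$, we can write $\Omega^{1/2}\Pi\,\Omega^{1/2}=\mu I+\Theta$, where
\[
\Theta=\frac{k(k-2)}{k-1}\,tt^T+\frac2{k-1}\,\Omega^{1/2}L_\sigma L_\sigma^T\Omega^{1/2}
\]
is positive semidefinite. Its trace is
\[
\tr\Theta=k\bigl((k-2)(\mu-1)+\tau\bigr),\qquad\tau:=\frac{2\delta}{(k-1)\rho}.
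\]
The determinant of $\rho$ is at most the product of its diagonal entries, so $\delta\le\rho(1-\rho)$. In particular $\tau<1$.

Let $z$ be the least eigenvalue of $Q$, and let $\mu w$ be the mean of the other $k-1$ eigenvalues. Thus $z=k\rho-(k-1)\mu w$. By Maclaurin's inequalities, the largest eigenvalue of $\adj Q$ is at most $(\mu w)^{k-1}$, and
\[
\tr\adj Q\le(\mu w)^{k-1}+(k-1)z(\mu w)^{k-2}.
\]
Therefore
\begin{align*}
\cE&\le\frac{\mu^{1-k}}k\tr\bigl((\mu I+\Theta)\adj Q\bigr)\\
&\le w^{k-2}\Bigl[\frac{\mu w+(k-1)z}k+\bigl((k-2)(\mu-1)+\tau\bigr)w\Bigr]
=w^{k-2}\bigl[(k-1)\rho-(k-2-\tau)w\bigr].
\end{align*}
The last expression is largest at $w=(k-2)\rho/(k-2-\tau)$. Using Bernoulli's inequality with exponent $(k-2)/2\ge1$, we conclude that
\[
\sqrt\cE\le\rho^{\,q}\Bigl(1-\frac\tau{k-2}\Bigr)^{-(k-2)/2}\le\frac{\rho^{\,q}}{1-\tau/2}=\rho^{\,q}+\frac{\delta\rho^{\,q}}{(k-1)\rho-\delta}.
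\]
Finally, $(k-1)\rho-\delta\ge\rho(k-2+\rho)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
After a rotation of the circle, $\rho=\frac12(1+r\cos2\theta)$ with $r=\sqrt{1-4\delta}$. Let $I_j(r)$ be the mean of $\rho^j$ over the circle, so that $I_q(1)$ is the mean of $|a_1|^{k-1}$. By Proposition~\ref{prop:circle} and Lemma~\ref{lem:E},
\begin{equation}\label{eq:last}
I_q(1)\,\frac{\Phi(Z)}{\Phi_0}\le I_q(r)+\delta\cdot\operatorname{mean}\frac{\rho^{\,q-1}}{k-2+\rho}.
\end{equation}

\medskip\noindent\textbf{The case $k=4$.}
Here $q=3/2$ and $I_q(1)=4/(3\pi)$. The binomial coefficients $\binom{3/2}{2j}$ are all positive, so $I_{3/2}$ is a convex function of $r^2$. Hence
\[
I_{3/2}(r)\le(1-4\delta)\frac4{3\pi}+4\delta\,\frac{\sqrt2}4 .
\]
The function $\sqrt\rho/(2+\rho)$ is concave on $[0,1]$, since its derivative $(2-\rho)/(2\sqrt\rho\,(2+\rho)^2)$ decreases. As $\rho$ has mean $1/2$, the mean in \eqref{eq:last} is at most $\sqrt2/5$. The right side of \eqref{eq:last} is thus at most
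\[
(1-4\delta)\frac4{3\pi}+4\delta\,\frac{3\sqrt2}{10}.
\]
So we may take $\varepsilon_4=4\bigl(1-9\sqrt2\,\pi/40\bigr)$. This is positive because $\pi^2<9.87<800/81$.

\medskip\noindent\textbf{The case $k\ge5$.}
Now $q\ge2$, and Jensen's inequality gives $2^qI_q(1)\ge(4I_2(1))^{q/2}\ge3/2$. Since $I_q$ is convex in $r$ and $1-r\ge2\delta$,
\[
I_q(r)\le rI_q(1)+(1-r)2^{-q}\le\Bigl(1-\frac{2\delta}3\Bigr)I_q(1).
\]
The function $I_{q-1}$ is even and convex in $r$, so $I_{q-1}(r)\le I_{q-1}(1)=\frac{k-1}{k-2}I_q(1)$. The mean in \eqref{eq:last} is therefore at most $\frac{k-1}{(k-2)^2}I_q(1)\le\frac49I_q(1)$. We may take $\varepsilon_k=2/9$.
\end{proof}

\subsection{\texorpdfstring{Mod-$2$ minimization of $P(E)$}{Mod-2 minimization of P(E)}}

\begin{theorem}\label{thm:min}
Let $m\ge5$. Every essential cycle $T$ satisfies
\[
\bM(T)\ge\bM(P(E))=\beta_{m-1}\vol(\Sp^m).
\]
If equality holds, then almost every normal plane of $T$ is special and $N_T=1$ almost everywhere.
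\end{theorem}

\begin{proof}
By Lemma~\ref{lem:geometry}, Theorem~\ref{thm:criterion} and Proposition~\ref{prop:key},
\[
\Phi_0\,\bM(P(E))\le\int\Phi(N_XT)\,d\|T\|\le\Phi_0\,\bM(T)-\varepsilon_k\Phi_0\int\delta(N_XT)\,d\|T\| .
\]
If $\bM(T)=\bM(P(E))$, then $\delta(N_XT)=0$ almost everywhere and equality holds in \eqref{eq:criterion}.
\end{proof}

\section{Uniqueness of the minimizers}\label{sec:unique}

Let $m\ge5$, and let $T$ be an essential cycle of least mass. We use the regularity theorem for mod $2$ minimizers \cite{Fed70,Sim93}, together with the analyticity of minimal submanifolds \cite{Mor66}. They state that $\spt T=\Reg T\cup\Sing T$, where $\Sing T$ is closed and has Hausdorff dimension at most $m-2$, and $\Reg T$ is an embedded real-analytic $m$-manifold carrying $T$.

\begin{lemma}\label{lem:continuation}
Let $\Sigma$ be a connected analytic $m$-manifold and $j:\Sigma\to M$ an analytic immersion. If $j$ maps a nonempty open set into $\spt T$, then $j(\Sigma)\subset\spt T$.
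\end{lemma}

\begin{proof}
The closed set $j^{-1}(\Sing T)$ is $\cH^{m-1}$-null, so its complement $\Sigma'$ is connected and dense. Near a regular point, $\spt T$ is the zero set of analytic functions. Hence the interior of $\Sigma'\cap j^{-1}(\spt T)$ is closed in $\Sigma'$. It is nonempty, so it equals $\Sigma'$. Now take closures.
\end{proof}

\begin{theorem}\label{thm:unique}
For $m\ge5$, every essential cycle of least mass is a Pontryagin cycle.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:min} and continuity, all normal planes of $\Reg T$ are special. We show that $T$ contains a one-parameter family of spheres $F(a,p)$, and then identify the family from the condition $N_T=1$.

\medskip\noindent\textbf{Step 1. A local family of spheres.}
Let $\omega=v\cdot dp$ be the contact form of $M$. It vanishes on every $F(a,p)$. It cannot vanish on a submanifold of dimension $m>k$, so there is an open set $U\subset\Reg T$ on which $\cD=TU\cap\ker\omega$ has rank $k$. At $X\in U$, the space $T_XU$ contains the tangent space of some $F(a,Xa)$, and this space must be $\cD_X$. It determines $a$ up to sign. After shrinking $U$, we may take $a=(\cos\phi,\sin\phi)$ to be an analytic function on $U$.

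Put $\tilde p=Xa$ and $\tilde v=XJa$. The form $(dX)a$ vanishes on $\cD$, so on $U$ we have
\[
d\tilde p=\tilde v\,d\phi+W\omega
\]
for some $\R^n$-valued function $W$. Apply $d$ and restrict to $\cD$, where both $\omega$ and $d\omega$ vanish. Since $d\tilde v=(dX)Ja-\tilde p\,d\phi$, we get $((dX)Ja)\wedge d\phi=0$ on $\cD$. The form $(dX)Ja$ is injective on $\cD$ and $k\ge2$. Thus $d\phi$, and hence $d\tilde p$, vanish on $\cD$.

The map $(a,\tilde p)$ therefore has rank at most one. It is not locally constant, because $\dim U>k$. Shrinking $U$ again, we find that its image is a regular analytic arc $\ell(s)=(a(s),p(s))$, $s\in I$, and that $U\subset\bigcup_sF(\ell(s))$.

\medskip\noindent\textbf{Step 2. The whole spheres lie in $\spt T$.}
Consider the sphere bundle $\{(s,X):X\in F(\ell(s))\}$ over $I$. Its projection to $M$ fails to be an immersion only where $Xa'(s)=p'(s)$. This happens at no more than one point of each sphere. So the set where the projection is an immersion is connected and dense, and it contains an open copy of $U$. By Lemma~\ref{lem:continuation}, $F(\ell(s))\subset\spt T$ for every $s\in I$.

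\medskip\noindent\textbf{Step 3. The arc spans a plane.}
As in Lie sphere geometry, give $\R^2\oplus\R^n$ the quadratic form $|p|^2-|a|^2$. The vectors $\ell(s)$ are null, and the maximal totally null subspaces are the graphs of the elements of $M$.

Suppose that the span of $\ell(I)$ contains a $3$-dimensional subspace $\Lambda$. Then $\Lambda$ is not totally null, so its null lines form a set of dimension at most one. The frames $E'$ whose graph meets $\Lambda\setminus\{0\}$ thus form a set of dimension at most $k+1<\dim M$. Choose $E'$ outside this set. The analytic curve
\[
\gamma(s)=p(s)-E'a(s)
\]
then spans a subspace of dimension at least three, and so does each of its subarcs.

Pass to a compact subinterval on which $\gamma\ne0$ and $s\mapsto[\gamma(s)]\in\RP^m$ is an embedding. In it choose $s_1<s_2<s_3$ with $\gamma(s_1),\gamma(s_2),\gamma(s_3)$ independent, and choose $\nu$ so that the numbers $\gamma(s_i)\cdot\nu$ alternate in sign. Then $\gamma\cdot\nu$ has two zeros in the subinterval. At each zero, $u=\gamma(s)/|\gamma(s)|$ satisfies $u\perp\nu$ and $r_uE'a(s)=p(s)$, so $r_uE'\in\spt T$ by Step 2. The two lines $[u]$ are distinct. All of this persists under small changes of $(E',\nu)$. Hence $N_T\ge2$ on a set of positive measure, contrary to Theorem~\ref{thm:min}.

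\medskip\noindent\textbf{Step 4. Conclusion.}
The span of $\ell(I)$ is now a plane containing infinitely many null lines. It is totally null, and so it is the graph of some $E\in M$. Thus $p(s)=Ea(s)$, and $U\subset P(E)$ by \eqref{eq:descriptions}. Lemma~\ref{lem:continuation}, applied to $P(E)\setminus\{E\}$, gives $P(E)\subset\spt T$. The two cycles have the same mass, so they coincide.
\end{proof}

\section{Full solution of the Gluck--Ziller problem}\label{sec:fields}

We now return to vector fields. The approximation of $v_E$ by smooth fields goes back to \cite{Ped93}; we include a short proof.

\begin{theorem}\label{thm:fields}
Let $m\ge5$.
\begin{enumerate}
\item Every $C^1$ unit vector field $v$ on the complement of a point of $\Sp^m$ satisfies
\[
\vol(v)\ge\beta_{m-1}\vol(\Sp^m),
\]
with equality if and only if $v$ is a Pontryagin field.
\item If $m$ is odd, the suitably oriented Pontryagin cycles are exactly the mass-minimizing integral cycles in the homology class of the graph of a unit vector field.
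\item If $m$ is odd, the infimum of $\vol(v)$ over smooth unit vector fields on $\Sp^m$ is $\beta_{m-1}\vol(\Sp^m)$, and it is not attained. Every minimizing sequence has a subsequence converging in $L^2$ to a Pontryagin field.
\end{enumerate}
In particular, the infimum on $\Sp^5$ is $128\pi^3/35$.
\end{theorem}

\begin{proof}
In stereographic coordinates $y\in\R^m$ centered at $e_1$, the field $v_E$ points in the direction of
\[
w(y)=e_2-\frac{2(y\cdot e_2)\,y}{|y|^2}.
\]
This map is nonconstant and homogeneous of degree zero, so $v_E$ has no continuous extension to $e_1$.

(1) We may assume that $\vol(v)<\infty$. The mod $2$ boundary of the graph of $v$ is a flat $(m-1)$-cycle supported in the fiber over the missing point. By the constancy theorem it is zero or the whole fiber. The fiber does not bound modulo $2$, so the graph is a cycle. It projects onto $\Sp^m$ with degree one and is therefore essential. The inequality follows from Theorem~\ref{thm:min}. In the case of equality, Theorem~\ref{thm:unique} gives $v=v_E$ almost everywhere for some $E$. By continuity the missing point is $e_1$, and $v=v_E$.

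(2) For odd $m$, projection gives an isomorphism $H_m(M;\Z)\cong H_m(\Sp^m;\Z)$. So $P(E)$, suitably oriented, is homologous to the graph of any unit vector field. An integral cycle in this class reduces modulo $2$ to an essential cycle of no greater mass. Hence $P(E)$ is minimizing. By Theorem~\ref{thm:unique}, any minimizer is carried by some $P(E)$ with multiplicity one. The regular part of $P(E)$ is connected, so the constancy theorem determines the orientation.

(3) By the Poincar\'e--Hopf theorem, $w:\Sp^{m-1}\to\Sp^{m-1}$ has degree zero. So there is a smooth map $\tilde w:\R^m\to\Sp^{m-1}$ that equals $w$ for $|y|\ge1$. Let $v_\epsilon$ be the smooth unit field with direction $\tilde w(y/\epsilon)$. It agrees with $v_E$ outside $\{|y|<\epsilon\}$. Inside that ball, $|\nabla v_\epsilon|\le C/\epsilon$, and $\nabla v_\epsilon$ has rank at most $m-1$ because its image is orthogonal to $v_\epsilon$. The ball thus contributes at most $C\epsilon^m\epsilon^{1-m}$ to the volume, and
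\[
\vol(v_\epsilon)\le\vol(v_E)+C\epsilon .
\]
Together with (1), this identifies the infimum. No smooth field attains it, since $v_E$ does not extend continuously.

Finally, let $v_j$ be a minimizing sequence. By the Federer--Fleming compactness theorem and (2), a subsequence of the graphs converges as currents to some $P(E)$. Testing against the forms $(v\cdot\psi(p))\,d\vol_{\Sp^m}$, for smooth maps $\psi:\Sp^m\to\R^n$, shows that $v_j\to v_E$ weakly in $L^2$. All these fields have unit length, so the convergence is strong. For $m=5$ we have $\beta_4=128/35$ and $\vol(\Sp^5)=\pi^3$.
\end{proof}

Together with \cite{GZ86}, this determines the infimum of the volume on every odd-dimensional unit sphere. Among the cycles $P(E)$, only the case $m=4$ is left undecided, since our proof of Proposition~\ref{prop:key} requires $k\ge4$. We do not know whether the Pontryagin cycle in the unit tangent bundle of $\Sp^4$ minimizes modulo $2$, although its tangent cone $C(2,3,1)$ does by \cite{CJZ26}.

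\end{document}
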